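\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=0.9in]{geometry}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\im}{im}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\dv}{\operatorname{\underline{dim}}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\title{Generic Bases and Weighted Caldero-Chapoton Functions from Quivers with Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

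\begin{document}
\maketitle

\begin{abstract}
Cerulli Irelli, Labardini-Fragoso, and Schr\"oer conjectured that the generic Caldero-Chapoton functions of a basic algebra form a basis of its Caldero-Chapoton algebra. We show that this fails for a non-degenerate potential on a quiver with four vertices. We then prove that the conjecture, with principal coefficients, holds for every quiver with analytic potential once Euler characteristics are weighted by the Behrend function. No finiteness condition is needed. It follows that every skew-symmetric cluster algebra with principal coefficients, ordinary or generalized, lies in a subalgebra of its upper cluster algebra which has a generic basis containing the cluster monomials.
\end{abstract}

\section{Introduction}

Fomin and Zelevinsky introduced cluster algebras as a setting for the study of canonical bases \cite{FZ}. Representation theory enters through the \emph{Caldero-Chapoton map} \cite{CC}, which records the Euler characteristics of the quiver Grassmannians of a module in a Laurent polynomial. Derksen, Weyman, and Zelevinsky showed that every cluster monomial of a skew-symmetric cluster algebra is the value of this map on a module over a Jacobian algebra \cite{DWZ1,DWZ2}. Cluster monomials rarely span. Dupont \cite{Dup} and Geiss, Leclerc, and Schr\"oer \cite{GLS} proposed completing them to a basis with the generic values of the map.

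The general form of this proposal is due to Cerulli Irelli, Labardini-Fragoso, and Schr\"oer \cite{CLS}. For any basic algebra, possibly of infinite dimension, the values of the map span an algebra. They conjectured that the generic values are a basis of it. This viewpoint also reaches the generalized cluster algebras of Chekhov and Shapiro \cite{CS}. Labardini-Fragoso and Velasco obtained such a basis for a polygon with one orbifold point \cite{LFV}. For unpunctured orbifolds with points of order three, Labardini-Fragoso and Mou recovered the cluster monomials \cite{LFM}, and Banaian and Valdivieso computed the map on string modules and certain band modules by snake graphs \cite{BV}. Lin studies further quivers with loops in \cite{Lin}. Our starting point is the question behind \cite{BV}: what algebra do these functions span, and does it have a generic basis?

Generic bases are known to exist for unipotent cells \cite{GLS} and for many surfaces \cite{GLFS,GLFW}. Building on work of Plamondon \cite{Pla}, Qin proved their existence for full-rank cluster algebras with a reddening sequence \cite{Qin}. Fei recently treated skew-symmetrizable cases under the same reachability condition \cite{Fei}. In all of these results the Jacobian algebra is finite-dimensional. Here we consider arbitrary quivers, and we prove three things.

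\begin{itemize}
\item The conjecture of \cite{CLS} is false (Theorem \ref{thm:counter}). In our example the quiver has no loops or 2-cycles, its exchange matrix is invertible, and the potential is polynomial and non-degenerate.
\item The conjecture becomes true, with principal coefficients, for \emph{every} quiver with analytic potential when each submodule is weighted by the Behrend function, suitably signed (Theorem \ref{thm:main}). Loops, 2-cycles, degenerate potentials, and infinite-dimensional Jacobian algebras are all allowed. This is our main result.
\item For a non-degenerate potential, the resulting basis is invariant under mutation and contains all cluster monomials. It spans an algebra between the cluster algebra and the upper cluster algebra (Theorem \ref{thm:cluster}). This applies to every skew-symmetric exchange matrix, and extends to generalized cluster algebras of all degrees (Corollary \ref{cor:gen}).
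\end{itemize}

Thus generic bases exist for all quivers, as do the theta bases of the middle cluster algebras of \cite{GHKK}. The weights come from Donaldson-Thomas theory \cite{Beh,JS}. Up to signs, the weighted $F$-polynomials are the perverse $F$-series of Hua and Keller \cite{HK}, who studied them along mutation sequences and expected them to behave well under deformation.

Our method is to deform a module to a generic one and follow the error. We encode an injective presentation as a potential on a framed quiver, as in \cite{CN}; see also \cite{Nag,Efi}. When the potential is perturbed, some critical points leave the nilpotent locus. We show that they are governed by new framed quivers whose modules are strictly smaller, and this gives an induction.

Section \ref{sec:background} recalls the conjecture, and Section \ref{sec:counter} disproves it. Section \ref{sec:milnor} contains two lemmas on Milnor fibers and the definition of the weighted map. Framed quivers are the subject of Section \ref{sec:framed}. Section \ref{sec:basis} proves the basis theorem, applies it to cluster algebras, and closes with examples.

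\section{Jacobian Algebras and Generic Functions}\label{sec:background}

We fix notation here, referring to \cite{DWZ1,CLS} for details. We work over $\C$. Vectors in $\N^n$ are compared componentwise, $|e|$ is the sum of the entries of $e$, and $\varepsilon_i$ is the $i$-th standard basis vector.

\subsection{The Caldero-Chapoton Map}

Let $Q$ be a finite quiver with vertices $1,\dots,n$. Paths are composed from left to right. A \emph{potential} is a possibly infinite sum $W=\sum c_ww$ over cycles of length at least two. It is \emph{analytic} if $|c_w|\le K^{|w|}$ for some $K$. Polynomial potentials are analytic. Let $\Lambda$ be the completed Jacobian algebra. By a \emph{module} we mean a finite-dimensional nilpotent representation of $Q$ killed by the cyclic derivatives of $W$. A potential is \emph{non-degenerate} if $Q$ has no loops or 2-cycles and no sequence of mutations of $(Q,W)$ creates a 2-cycle.

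\begin{theorem}[{\cite[Theorem 1.1]{HK}}]\label{thm:HK}
Every quiver without loops and 2-cycles has a non-degenerate analytic potential. Mutations of an analytic potential can be chosen analytic.
\end{theorem}

Let $C=(c_{ij})$, where $c_{ij}=\#\{j\to i\}-\#\{i\to j\}$, and put $\hat y_j=y_j\prod_ix_i^{c_{ij}}$. A \emph{decorated module} is a pair $(M,v)$ with $v\in\N^n$. Its $g$-vector, $F$-polynomial, and Caldero-Chapoton function with principal coefficients are
\begin{gather*}
g_i=-\dim\Hom(S_i,M)+\dim\Ext^1(S_i,M)+v_i,\\
F_M(y)=\sum_e\chi(\Gr_e(M))\,y^e,\qquad CC(M,v)=x^gF_M(\hat y).
\end{gather*}
Setting every $y_j=1$ gives the \emph{coefficient-free} function. Let $\mathcal G\subseteq\Z^n$ be the set of $g$-vectors of decorated modules.

\subsection{General Presentations}\label{sec:pres}

Let $I_i$ be the injective envelope of $S_i$ among locally nilpotent representations of $\Lambda$, and write $I^{\mathbf a}=\bigoplus I_i^{a_i}$. Given $\mathbf a,\mathbf b\in\N^n$, adjoin to $Q$ a vertex $\infty$ with $a_i$ arrows $\beta\colon i\to\infty$ and $b_i$ arrows $\alpha\colon\infty\to i$.

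A homomorphism from a module $U$ to $I^{\mathbf a}$ amounts to a linear form on $U_{s(\beta)}$ for each $\beta$. It is injective exactly when no nonzero submodule is killed by all these forms. A homomorphism $I^{\mathbf a}\to I^{\mathbf b}$ is represented by a possibly infinite linear combination $f=\sum_\alpha\alpha f_\alpha$ of cycles $\alpha p\beta$, with $p$ a path in $Q$. The image of $U$ lies in $\ker f$ exactly when the linear forms $f_\alpha(U,\beta)$ on $U_{t(\alpha)}$ all vanish.

By considering composition series, we see that
\begin{equation}\label{eq:bound}
\dv\ker f\le d\iff\Gr_e(\ker f)=\emptyset\text{ for all }e\not\le d\text{ with }|e|\le|d|+1.
\end{equation}
This is a Zariski open condition on the terms of $f$ with $|p|\le|d|$. When it holds, those terms determine the kernel. A finite-dimensional kernel has a unique decoration with $g$-vector $\mathbf b-\mathbf a$, and every decorated module arises in this way.

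The generic functions of \cite{CLS} are the generic values of $CC$ on the \emph{strongly reduced} components of the varieties of decorated modules. We only need the following description. It is Plamondon's theorem applied to the truncations of $\Lambda$, as in \cite{CLS}.

\begin{theorem}[\cite{Pla,CLS}]\label{thm:param}
Taking generic $g$-vectors is a bijection from the strongly reduced components to $\mathcal G$. If $\mathbf b-\mathbf a=g\in\mathcal G$, then the general member of the corresponding component $Z_g$ is the decorated kernel of a general homomorphism $I^{\mathbf a}\to I^{\mathbf b}$.
\end{theorem}

Write $CC_g$ for the generic value on $Z_g$, and $D(g)$ for the dimension vector of $Z_g$. By \eqref{eq:bound}, $D(g)\le\dv M$ whenever $(M,v)$ has $g$-vector $g$. For Jacobian algebras, the conjecture reads as follows.

\begin{conjecture}[\cite{CLS}]
The coefficient-free functions $CC_g$, $g\in\mathcal G$, form a $\C$-basis of the algebra $\mathcal A_\Lambda$ spanned by all coefficient-free functions $CC(M,v)$.
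\end{conjecture}

\section{A Counterexample}\label{sec:counter}

In this section all functions are coefficient-free. The quiver $Q$ has three arrows $a_i,b_i,c_i\colon i\to i+1$ for each $i\in\{1,2,3\}=\Z/3$, and two arrows from each of $1,2,3$ to a fourth vertex. The potential is
\[
W=W_0+\tfrac12(c_1c_2c_3)^2+\tfrac13(a_1a_2a_3)^3,\qquad
W_0=\sum_{i\in\Z/3}(a_ib_{i+1}c_{i+2}-b_ia_{i+1}c_{i+2}).
\]
We have $\hat y_i=x_{i+1}^3x_{i-1}^{-3}x_4^2$ for $i\in\Z/3$, so $\hat y_1\hat y_2\hat y_3=x_4^6$. The Pfaffian of $C$ is $18$.

\subsection{Non-degeneracy}

\begin{lemma}\label{lem:nondeg}
The potential $W$ is non-degenerate.
\end{lemma}

\begin{proof}
First restrict to the vertices $1,2,3$. There $W_0$ is the McKay potential of $\Z/3$ acting by scalars on $\C^3$, which is non-degenerate \cite[Corollary 4.1.2]{TV}. Put $W_t=W_0+t(W-W_0)$ and fix a sequence of mutations. Premutation uses only ring operations on coefficients. So does the reduction in \cite[Section 4]{DWZ1}, once a maximal minor of each matrix of coefficients of 2-cycles has been inverted. At each step we can choose these minors nonzero at $t=0$. Hence the sequence creates no 2-cycles for all but finitely many $t$. There are countably many sequences, so some $W_t$ with $t\ne0$ is non-degenerate. Rescaling the arrows $a_i,b_i,c_i$ by three scalars with product $1$ turns $W_t$ into $W$.

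To add the fourth vertex we use forks. A \emph{fork with point of return $k$} is a non-acyclic quiver with at least two arrows between any two vertices, satisfying two conditions. The predecessors of $k$ span an acyclic subquiver, as do its successors. For each path $i\to k\to j$, the number of arrows $j\to i$ exceeds both the number $i\to k$ and the number $k\to j$. In particular, deleting $k$ leaves an acyclic quiver. Mutating a fork at $k'\ne k$ gives a fork with point of return $k'$ \cite[Lemma 2.5]{War}.

The quiver $\mu_1Q$ has arrows
\[
1\xrightarrow{3}3,\quad2\xrightarrow{3}1,\quad4\xrightarrow{2}1,\quad3\xrightarrow{6}2,\quad3\xrightarrow{8}4,\quad2\xrightarrow{2}4,
\]
so it is a fork with point of return $1$. Since $\mu_4Q\cong Q^{\mathrm{op}}$, symmetry shows that $\mu_iQ$ and $\mu_i\mu_4Q$ are forks with point of return $i$ for all $i\le3$.

Consider a mutation sequence without immediate repetitions. We show by induction that all restrictions to three vertices remain non-degenerate. Restriction commutes with mutation at a retained vertex \cite{LF}. So after mutating at $k$, the triples containing $k$ are non-degenerate, and in particular there are no 2-cycles. The remaining triple is unchanged if this is an initial mutation at $4$, and is acyclic otherwise.
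\end{proof}

\subsection{Two Uniserial Modules}

Every word in $a,b,c$ lifts to a unique path ending at $3$. This identifies $\Lambda e_3$ with
\[
R=\C\langle\!\langle a,b,c\rangle\!\rangle\big/\overline{(ab-ba+c^5,\ bc-cb+a^8,\ ca-ac)}.
\]
A homomorphism $I_3\to I_2^2$ is given by two series $u,u'$ in words of length $1$ modulo $3$. Its kernel is the continuous dual of $N=R/(Ru+Ru')$.

\begin{lemma}\label{lem:uniserial}
For general $(u,u')$, the module $N$ is uniserial of length $5$. For $(u,u')=(b,c)$, it is uniserial of length $8$.
\end{lemma}

\begin{proof}
Let $\mathfrak m$ be the maximal ideal of $R$. The associated graded ring of $R$ is commutative, and $R/\mathfrak m^5=\C[a,b,c]/(a,b,c)^5$. Suppose that $c$ and the linear parts of $u,u'$ are independent. Then $\mathfrak m^jN/\mathfrak m^{j+1}N$ is spanned by $c^j$, and $N/\mathfrak m^5N$ has length $5$. In particular, the generator of $N$ is killed by $a-A(c)$ and $b-B(c)$ for some power series $A,B$. It is then killed by their commutator. Modulo $\mathfrak m^6$ the element $c$ is central and this commutator equals $-c^5$. Therefore $\mathfrak m^5N=\mathfrak m^6N$, and so $\mathfrak m^5N=0$.

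For $(u,u')=(b,c)$, the radical layers are spanned by the powers of $a$, and $a^8=cb-bc$ kills the generator. The length is exactly $8$ because $\C[a]/(a^8)$ is a quotient of $R$ in which $b=c=0$.
\end{proof}

\begin{theorem}\label{thm:counter}
For this non-degenerate quiver with potential, the Laurent polynomial
\[
\vartheta=\frac{x_2^3+x_1^3x_4^2+x_3^3x_4^4}{x_2x_3}
\]
lies in $\mathcal A_\Lambda$ but not in the span of the generic Caldero-Chapoton functions.
\end{theorem}

\begin{proof}
Let $g=2\varepsilon_2-\varepsilon_3$, so that $\vartheta=x^g(1+\hat y_3+\hat y_2\hat y_3)$. The two kernels given by Lemma \ref{lem:uniserial} have composition factors $S_3,S_2,S_1,S_3,\dots$, starting from the socle. Their functions are therefore
\[
CC_g=\vartheta\,(1+x_4^6)\qquad\text{and}\qquad\vartheta\,(1+x_4^6+x_4^{12}).
\]
There is no path from $4$ to $3$, so $\Hom(I_3,I_4)=0$. Hence $CC_{g+6k\varepsilon_4}=x_4^{6k}CC_g$ for $k\ge0$. Subtracting $CC_{g+6\varepsilon_4}$ from the second function shows that $\vartheta\in\mathcal A_\Lambda$. Moreover, for every $m$,
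\begin{equation}\label{eq:tail}
\vartheta-\sum_{k<m}(-1)^kCC_{g+6k\varepsilon_4}=(-1)^mx_4^{6m}\vartheta.
\end{equation}

Since $C$ is invertible, we can grade the Laurent ring by $\mathbb Q$ so that every $\hat y_j$ has degree $1$. Then $CC_h$ is $x^h$ plus terms of higher degree. Thus the $CC_h$ are independent, and the lowest degree in a linear combination of them is the least $\deg x^h$ with nonzero coefficient. Suppose that $\vartheta$ is such a combination. The right side of \eqref{eq:tail} has lowest degree $\deg x^g+3m$. So $CC_{g+6k\varepsilon_4}$ has coefficient $(-1)^k$ in $\vartheta$ for all $k<m$. As $m$ is arbitrary, this is impossible.
\end{proof}

Spanning also fails with principal coefficients, since we could otherwise set $y=1$.

\section{Milnor Fibers and Weighted Functions}\label{sec:milnor}

The Euler characteristic of a critical locus can change under deformation even when no point escapes. We now recall the weights which correct this.

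\subsection{Vanishing Cycles}

Integrals are taken with respect to the compactly supported Euler characteristic. They satisfy Fubini's theorem on bounded subanalytic sets. Let $G$ be a holomorphic function on a complex manifold, and let $\varphi$ be a constructible function. For $x\in G^{-1}(0)$, let $\Psi_G\varphi(x)$ be the integral of $\varphi$ over the Milnor fiber of $G$ at $x$, and let $\Phi_G\varphi(x)=\varphi(x)-\Psi_G\varphi(x)$. Extend both functions by zero. Put
\[
\nu_G(x)=(\Phi_{G-G(x)}1)(x)=1-\chi(\text{Milnor fiber at }x).
\]
We use the following standard facts; see \cite{Dim}.
\begin{itemize}
\item The operators $\Psi_G$ and $\Phi_G$ preserve constructibility and commute with proper pushforward.
\item The function $\nu_G$ vanishes outside $\Crit G$ and is compatible with pullback along submersions.
\item (Thom-Sebastiani) We have $\nu_{G(x)+G'(x')}=\nu_G\,\nu_{G'}$. A non-degenerate quadratic form in $r$ variables has $\nu=(-1)^r$ at the origin.
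\end{itemize}

In the next two lemmas, $Y$ is a complex manifold with a proper holomorphic map $\pi$ to an open ball about $0\in\C^m$. We write $Y_\rho=\{|\pi|\le\rho\}$, and $G$ is a holomorphic function vanishing on $Y_0$. Near $Y_0$, all critical points of $G$ have value $0$, so $\nu_G=\Phi_G1$ there.

The first lemma is a formula of L\^e-Iomdin type. For algebraic functions, compare \cite[Theorem 5.7]{GLM}. We prove the analytic version that we need.

\begin{lemma}\label{lem:iomdin}
Let $\ell$ be a coordinate of $\pi$. For $N\gg0$ and $0<|\epsilon|\ll\rho\ll1$, the following hold.
\begin{enumerate}
\item Near $Y_0$, we have $\Crit(G+\ell^N)=\Crit G\cap\{\ell=0\}$.
\item $\displaystyle\int_{Y_0}\nu_{G+\ell^N}=\int_{Y_0}\nu_G-N\int_{Y_\rho\cap\{\ell=\epsilon\}}\nu_G$.
\item On $Y_\rho\cap\{\ell=\epsilon\}$, we have $\Phi_G1=\Phi_G1_{\{\ell=\epsilon\}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
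Pushing forward by $\pi$ shows that the last integral in (2) is $\int_{Y_0}\Psi_\ell\Phi_G1$. So (2) and (3) follow from the case $\varphi=1$ of
\begin{equation}\label{eq:iomdin}
\Phi_{G+\ell^N}\varphi=\Phi_G\varphi-N\Psi_\ell\Phi_G\varphi\ \text{ on }Y_0,\qquad
1_{\{\ell=\epsilon\}}\Phi_G\varphi=\Phi_G(1_{\{\ell=\epsilon\}}\varphi)\ \text{ on }Y_\rho.
\end{equation}
These identities are immediate if $\varphi$ is supported on $\{G=0\}$ or on $\{\ell=0\}$. The lemma is therefore clear on components where $G\ell$ vanishes identically. Elsewhere, choose a resolution near $Y_0$ which is an isomorphism over $\{G\ell\ne0\}$ and gives $G\ell$ normal crossings. The pushforward of $1$ differs from $1$ by a function supported on $\{G\ell=0\}$. It thus suffices to check \eqref{eq:iomdin} for $\varphi=1$ on the resolution, near each point above $Y_0$. There $G$ and $\ell$ are monomials times units. Take $N$ larger than all the exponents, which are bounded by compactness.

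Suppose first that every variable dividing $G$ divides $\ell$. Then $G+\ell^N$ is $G$ times a unit, and $G\ne0$ wherever $\ell\ne0$. Both identities follow.

Otherwise we can absorb both units into the coordinates. Write $\ell=z^q$ and $G=z^{q'}w^{q''}$, where every $z$-variable occurs in $\ell$ and $q''\ne0$. Where $\ell\ne0$, the factor $z^{q'}$ can be absorbed into a $w$-variable, which gives the second identity. For the first, choose positive weights giving $G$ and $\ell^N$ the same degree. We may then replace Milnor fibers by global level sets. Put $A=\chi\{z^q=1\}$ and $B=\chi\{w^{q''}=1\}$. Then $\Psi_\ell\Phi_G1(0)=A(1-B)$. The sets $\{G=1\}$ and $\{G+\ell^N=1\}$ agree where $\ell=0$. Project their remaining parts to the $z$-torus, which has Euler characteristic zero. All fibers have Euler characteristic $B$, except that those of the second set over $\{\ell^N=1\}$ are cones. Hence
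\[
\chi\{G+\ell^N=1\}-\chi\{G=1\}=NA(1-B),
\]
as required.

For (1), the two critical loci clearly agree on $\{\ell=0\}$. A critical point of $G+\ell^N$ near $Y_0$ with $\ell\ne0$ would have $G=-\ell^N\ne0$, and would lift to the resolution. In the first local model this equation has no solution. In the second, $w_j\,\partial_{w_j}(G+\ell^N)=q''_jG\ne0$ for some $j$.
\end{proof}

The second lemma is the conservation of Parusi\'nski's generalized Milnor number \cite{Par}.

\begin{lemma}\label{lem:conserve}
Suppose that $\Crit G\subseteq Y_0$ near $Y_0$. For almost all small $\rho$, and every holomorphic $G'$ sufficiently close to $G$ on a neighborhood of $Y_\rho$, we have $\int_{Y_\rho}\nu_{G'}=\int_{Y_0}\nu_G$.
\end{lemma}

\begin{proof}
By Sard's theorem, for almost all small $\rho$ the boundary $\partial Y_\rho$ is smooth and transverse to $G^{-1}(0)$. Choose $\eta>0$ so that it is transverse to $G^{-1}(c)$ for $|c|\le\eta$. This persists for $G'$ near $G$, and the critical values of $G'$ on $Y_\rho$ satisfy $|c|<\eta$. The compact spaces $T=Y_\rho\cap\{|G'|\le\eta\}$ and $T_\eta=Y_\rho\cap\{G'=\eta\}$ do not depend on $G'$ up to homeomorphism. The map $G'$ from $T$ to the disk is a fibration away from finitely many critical values $c$. The fiber over such a value has Euler characteristic $\chi(T_\eta)+\int_{Y_\rho\cap\{G'=c\}}\nu_{G'}$. Hence $\int_{Y_\rho}\nu_{G'}=\chi(T)-\chi(T_\eta)$, which does not depend on $G'$.
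\end{proof}

\subsection{The Weighted Caldero-Chapoton Map}

From now on, $Q$ is any finite quiver and $W$ is any analytic potential. The function $\Tr W$ is holomorphic near the nilpotent cone of the space $\Rep(Q,e)$ of representations. Its nilpotent critical points are the $\Lambda$-modules.

\begin{definition}
For a nilpotent representation $U$, let $\nu(U)=\nu_{\Tr W}(U)$. The \emph{weighted $F$-polynomial} and the \emph{weighted Caldero-Chapoton function} are
\[
F^\nu_M(y)=\sum_ey^e\int_{U\in\Gr_e(M)}\nu(U),\qquad CC^\nu(M,v)=x^gF^\nu_M(\hat y).
\]
\end{definition}

Up to a sign depending only on $e$, the weight $\nu$ is the Behrend function of the stack of modules \cite{Beh}. It is analytically constructible on the projective variety $\Gr_e(I^e)$, in which every module of dimension $e$ occurs. By Chow's theorem it is algebraically constructible. Hence $F^\nu_M$ has a generic value $F^\nu_g$ on $Z_g$, with constant term $1$. We put
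\[
X_g=x^gF^\nu_g(\hat y)\qquad(g\in\mathcal G).
\]

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item We have $F^\nu_{M\oplus M'}=F^\nu_MF^\nu_{M'}$.
\item The weight $\nu$ is unchanged by adding a trivial potential, and by a right-equivalence between analytic potentials.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The circle which rescales $U'$ acts on the Milnor fiber at $U\oplus U'$. Its fixed locus is the Milnor fiber on the block diagonal matrices. By Thom-Sebastiani, $\nu(U\oplus U')=\nu(U)\nu(U')$; this is one of the identities of \cite{JS}. Now rescale $M'$. This acts on $\Gr_e(M\oplus M')$ preserving $\nu$, and its fixed points are the submodules $U\oplus U'$.

(2) A trivial potential adds a non-degenerate quadratic form in an even number of variables. A right-equivalence identifies the formal germs of the two trace functions at corresponding nilpotent points. By Artin approximation \cite{Art}, the convergent germs are then isomorphic.
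\end{proof}

By part (1), the $\Z[y^{\pm1}]$-span of all functions $CC^\nu(M,v)$ is an algebra. We denote it by $\mathcal A^\nu(Q,W)$.

\section{Framed Quivers}\label{sec:framed}

The polynomials $F_M^\nu$ belong to a larger family which is better suited to induction. We fix $d\in\N^n$ and consider only dimension vectors $e$ with $|e|\le|d|+1$.

\subsection{Framings}

\begin{definition}
Adjoin to $Q$ the vertex $\infty$ and the arrows $\alpha,\beta$ of Section \ref{sec:pres}, together with loops $s_1,\dots,s_r$ at $\infty$. A \emph{framing} is an analytic potential $P$ on this quiver whose terms avoiding $\infty$ add up to $W$. Let $f$ be the sum of its terms of the form $\alpha p\beta$, and let $h$ be the sum of its terms involving only the $s_j$. The \emph{$g$-vector} of $P$ is $\mathbf b-\mathbf a$. We say that $P$ is \emph{bounded by $d$} if $\dv\ker f\le d$.
\end{definition}

We study representations $V=(U,\beta,\alpha,s)$ of the framed quiver with $V_\infty=\C$, and we write $\dv V=\dv U$. Call $V$ \emph{cocyclic} if it has no nonzero subrepresentation vanishing at $\infty$. This is a stability condition. The cocyclic representations of dimension $e$ therefore have a smooth moduli space $H_e$, a free quotient by $\GL_e$, which is projective over the affine quotient \cite{King}.

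Let $\pi\colon H_e\to\C^m$ record the traces of all cycles up to a fixed length. We take this length to be at least $|d|+2$, and large enough that these traces generate the invariants for all our $e$ \cite{LP}. Then $\pi$ is proper, and $H_e^{\mathrm{nil}}=\pi^{-1}(0)$ is the nilpotent locus. Every representation with $\pi$ small is isomorphic to one with small matrices. So $G=\Tr P$ is holomorphic over a ball about $0$, and we are in the setting of Section \ref{sec:milnor}. For $P$ bounded by $d$, define
\[
F(P)=\sum_ey^e\int_{H_e^{\mathrm{nil}}}\nu_G.
\]

\begin{lemma}\label{lem:framing}
\begin{enumerate}
\item We have $\Crit G\cap H_e^{\mathrm{nil}}=\Gr_e(\ker f)$. In particular, $F(P)$ does not depend on $d$.
\item If $(M,v)$ has $g$-vector $g$ and $\dv M\le d$, then $F^\nu_M=F(P)$ for some framing $P$ with $g$-vector $g$ bounded by $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that the cycles $\alpha p\beta$ with $|p|\le|d|$ vanish on a cocyclic $V$. The images of the arrows $\alpha$ then generate a subrepresentation vanishing at $\infty$, so $\alpha=0$. Thus $\alpha=s=0$ on $H_e^{\mathrm{nil}}$. Up to terms of order at least two in $(\alpha,s)$, we have
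\[
G=\Tr W(U)+\sum_\alpha\langle f_\alpha(U,\beta),\alpha\rangle.
\]
A point with $\alpha=s=0$ is therefore critical exactly when $U$ is critical for $\Tr W$ and all $f_\alpha(U,\beta)$ vanish. Now apply Section \ref{sec:pres}.

(2) Choose a polynomial $f$ with decorated kernel $(M,v)$. Take one loop $s_w$ for each cycle $w=\alpha p\beta$ with $|p|\le|d|$, and let $P=W+f+\sum s_ww$. Then $G=\Tr W(U)+\sum_\alpha\langle\sigma_\alpha,\alpha\rangle$, where $\sigma_\alpha=f_\alpha+\sum s_{\alpha p\beta}\,p\beta$. On a cocyclic representation, the forms $p\beta$ span each $U_i^*$. So $\sigma$ is a submersion as a function of $s$, and can replace some of the $s_w$ as coordinates. In these coordinates, $G$ is $\Tr W$ plus a non-degenerate quadratic form in an even number of other variables. Hence $\nu_G=\nu(U)$ on $\Gr_e(M)$.
\end{proof}

\subsection{Cores}

A cocyclic representation $E$ has a smallest subrepresentation $V$ such that $E/V$ is nilpotent and vanishes at $\infty$. We call $V$ the \emph{core} of $E$. It is cocyclic, it has no quotient $S_i$ with $i\le n$, and $\pi(V)=\pi(E)$. If $E$ is critical, then so is $V$, since the cyclic derivatives vanish on subrepresentations.

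The next lemma shows that the representations with a given core are described by another framing of the \emph{same} potential $W$. The construction is a form of the Ext-quiver of \cite{LP,Toda}.

\begin{lemma}\label{lem:core}
Let $P$ be a framing with $g$-vector $g$ bounded by $d$. Let $P'=P+tR$, where $R$ is an analytic combination of cycles through $\infty$, single loops being allowed. Let $\rho$ be small, and let $|t|\ll\rho$.

To each core $V$ which is critical for $G'=\Tr P'$ and has $|\pi(V)|\le\rho$, one can attach a framing $P'_V$ with $g$-vector $g+C\dv V$, bounded by $d-\dv V\in\N^n$. For every closed semialgebraic subset $\Sigma$ of the closed ball of radius $\rho$,
\begin{equation}\label{eq:core}
\sum_ey^e\int_{H_e\cap\pi^{-1}(\Sigma)}\nu_{G'}=\int_Vy^{\dv V}F(P'_V),
\end{equation}
where $V$ runs over the critical cores with $\pi(V)\in\Sigma$. If $\dv V=0$, then $P'_V$ is obtained from $P'$ by translating the loops by $V\in\C^r$ and dropping the constant term.
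\end{lemma}

\begin{proof}
\emph{The framing.} For $i\le n$, put $V_i^{\mathrm{in}}=\bigoplus_{j\to i}V_j$ and $V_i^{\mathrm{out}}=\bigoplus_{i\to j}V_j$, summing over arrows of the framed quiver. The map $V_i\to V_i^{\mathrm{out}}$ is injective, and $V_i^{\mathrm{in}}\to V_i$ is surjective. Choose splittings $V_i^{\mathrm{out}}=V_i\oplus A_i$ and $V_i^{\mathrm{in}}=V_i\oplus B_i$, where $B_i$ is the kernel.

Frame $Q$ anew, with $\dim A_i$ arrows $i\to\infty$, with $\dim B_i$ arrows $\infty\to i$, and with one loop for each matrix entry of $V$. We have
\[
\dim B_i-\dim A_i=\dim V_i^{\mathrm{in}}-\dim V_i^{\mathrm{out}}=(g+C\dv V)_i.
\]
A representation of the new quiver consists of a representation $U$ of $Q$, maps $\beta\colon U_i\to A_i$ and $\alpha\colon B_i\to U_i$, and matrices $s$. It defines a representation of the old framed quiver on $V\oplus U$, with block matrices
\begin{equation}\label{eq:block}
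\begin{pmatrix}V+s&\beta\\ \alpha&U\end{pmatrix}.
\end{equation}
Substitute these in $P'$, expand the trace as a sum of cycles in the new arrows, and drop the constant term. This defines $P'_V$. Its terms avoiding $\infty$ add up to $W$. It has no linear terms, because $V$ is critical. For $\rho$ small we can take the matrices of $V$ small. The expansion then converges absolutely when each new arrow is replaced by a small positive number, so $P'_V$ is analytic.

\emph{The weights.} Combine the map \eqref{eq:block} with the action of $\GL(V\oplus U)$. The result is a submersion at the origin, since $A_i$ and $B_i$ give complements to the off-diagonal orbit directions at $V\oplus0$. The set where it is a submersion is open and invariant under $\GL(U)$. It therefore contains every nilpotent point. So \eqref{eq:block} preserves both $\nu$ and criticality at nilpotent points.

\emph{The fiber over $V$.} We claim that \eqref{eq:block} gives a bijection from the nilpotent cocyclic representations $(U,\beta)$ of the new quiver to the cocyclic representations with core $V$, up to isomorphism. Consider an extension of a nilpotent representation $U$ of $Q$ by $V$, with off-diagonal maps $U_i\to V_i^{\mathrm{out}}$. Change the vector space splitting by $\gamma\in\bigoplus\Hom(U_i,V_i)$. This changes the $V_i$-components of these maps by $\gamma-T\gamma$, where $T$ involves precomposition with the arrows of $U$ and is therefore nilpotent. So there is exactly one splitting for which the maps land in $A_i$. In this splitting, the vectors at $i$ killed by all arrows are the same for the extension as for $(U,\beta)$. A subrepresentation of the extension vanishing at $\infty$ meets $V$ trivially, so it is nilpotent. Hence the extension is cocyclic exactly when $(U,\beta)$ is. Finally, $V$ has no nontrivial automorphism fixing $V_\infty$. This proves the claim.

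\emph{The bound.} For $e\not\le d$, the function $G$ has no critical point on $H_e^{\mathrm{nil}}$. By properness, $G'$ has none on $H_e\cap\{|\pi|\le\rho\}$. Thus $\dv V\le d$. By the preceding paragraphs, Lemma \ref{lem:framing}(1), and \eqref{eq:bound}, the framing $P'_V$ is bounded by $d-\dv V$. The map $E\mapsto V$ is constructible, and Fubini's theorem for it gives \eqref{eq:core}.
\end{proof}

\subsection{Isolated Framings}

Call a framing \emph{isolated} if, for each $e$, every critical point of $G$ near $H_e^{\mathrm{nil}}$ lies in $H_e^{\mathrm{nil}}$. Let $\ell_1,\dots,\ell_q$ list the loops $s_j$ and the cycles $\alpha p\beta$ with $|p|\le|d|$. Since $V_\infty=\C$, we have $\Tr(\ell_j^N)=(\Tr\ell_j)^N$.

\begin{lemma}\label{lem:isolate}
If $P$ is bounded by $d$, then $P+\ell_1^{N_1}+\dots+\ell_q^{N_q}$ is isolated for $3\ll N_1\ll\dots\ll N_q$. It has the same $f$ as $P$, and the same quadratic part of $h$.
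\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:iomdin}(1) repeatedly. The critical points near $H_e^{\mathrm{nil}}$ are the critical points of $G$ on which all $\ell_j$ vanish. As in Lemma \ref{lem:framing}, they satisfy $\alpha=s=0$, the Jacobian relations of $W$, and $f_\alpha(U,\beta)=0$. We must show that $U$ is nilpotent. By curve selection, it suffices to do so along a holomorphic curve $(U(t),\beta(t))$ of such points with $U(0)$ nilpotent.

Reduce the curve modulo $t^k$, and regard the result as a complex representation $U^{(k)}$. It is filtered by copies of $U(0)$, so it is nilpotent and is a $\Lambda$-module. Composing $\beta(t)$ with the $k$ coefficient functionals of $\C[t]/(t^k)$ gives a homomorphism $U^{(k)}\to(\ker f)^k$. Its kernel is the largest submodule killed by $\beta(t)$, which is stable under $t$. If nonzero, it would meet $t^{k-1}U^{(k)}\cong U(0)$, contrary to cocyclicity. So $U^{(k)}$ embeds in $(\ker f)^k$ and is killed by all paths of length $|d|$. This holds for every $k$. Hence these paths kill $U(t)$.
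\end{proof}

\section{The Generic Basis}\label{sec:basis}

We first expand the polynomial of an arbitrary framing in generic ones. We then compare the resulting bases across a mutation.

\subsection{Spanning}

Let $L(g,d)\subseteq\Z[y]$ be the $\Z$-span of the finitely many polynomials
\[
y^eF^\nu_{g+Ce}\qquad\text{with}\quad e\in\N^n,\quad g+Ce\in\mathcal G,\quad e+D(g+Ce)\le d.
\]
Let $L^+(g,d)$ be the span of those with $e\ne0$.

\begin{proposition}\label{prop:span}
If $P$ is a framing with $g$-vector $g$ bounded by $d$, then $F(P)\in L(g,d)$.
\end{proposition}

\begin{proof}
We use induction on $|d|$. Write $L^+=L^+(g,d)$. For $e\ne0$ we have $y^eL(g+Ce,d-e)\subseteq L^+$. So the inductive hypothesis gives the following, which is vacuous when $d=0$:
\begin{equation}\label{eq:lower}
\text{in \eqref{eq:core}, the cores with $\dv V\ne0$ contribute an element of $L^+$.}
\end{equation}
Fix $\mathbf a$ and $\mathbf b$ as in $P$. Let $\mathcal C_r$ be the set of framings with these multiplicities and $r$ loops which are bounded by $d$. Deleting the loops of $P$ and applying Lemma \ref{lem:isolate} gives an isolated $P_0\in\mathcal C_0$. Put $L'=\Z F(P_0)+L^+$. We show by a second induction, on $r$, that $F(P)\in L'$ for every $P\in\mathcal C_r$.

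\medskip\noindent\emph{Step 1: the modification in Lemma \ref{lem:isolate} preserves $F(P)$ modulo $L'$.}
It suffices to add one power $\ell^N$. By Lemma \ref{lem:iomdin}(2) and \eqref{eq:core},
\[
F(P+\ell^N)=F(P)-N\int_Vy^{\dv V}F(P_V),
\]
where $V$ runs over the critical cores with $|\pi(V)|\le\rho$ and $\ell(V)=\epsilon$. By \eqref{eq:lower}, only those with $\dv V=0$ matter. They can occur only if $\ell$ is one of the loops $s_j$. In that case, Lemma \ref{lem:iomdin}(3) says that $F(P_V)$ is unchanged when this loop is deleted from $P_V$. The result lies in $\mathcal C_{r-1}$, so $F(P_V)\in L'$.

\medskip\noindent\emph{Step 2: if $h$ has a non-degenerate Hessian at $0\in\C^r$, then $F(P)\in L'$.}
This hypothesis always holds when $r=0$. By Step 1, we may assume that $P$ is isolated. The framing $P_0+\sum s_j^2$ is also isolated, and its polynomial is $(-1)^rF(P_0)$. Join the two by
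\[
P^t=(1-t)\Bigl(P_0+\sum s_j^2\Bigr)+tP,\qquad t\in\C,\quad|t|<2.
\]
Call $t$ \emph{good} if $P^t$ is bounded by $d$, has non-degenerate Hessian, and is isolated. Both $0$ and $1$ are good. The first two conditions are Zariski open. For the third, the set of pairs $(t,\pi(E))$ with $E\in H_e$ critical for $\Tr P^t$ is analytic, by the proper mapping theorem. The framing $P^t$ fails to be isolated exactly when, for some $e$, the fiber of this set over $t$ has positive dimension at $0$. By semicontinuity of fiber dimension, such $t$ form a proper analytic subset of the disk. Hence the good $t$ form a connected open set.

Let $t_0$ be good, and let $t$ be close to $t_0$. By Lemma \ref{lem:conserve}, $F(P^{t_0})$ equals the left side of \eqref{eq:core} for $P'=P^t$, with $\Sigma$ a small ball. Since the Hessian is non-degenerate, the only critical core with $\dv V=0$ is the origin. It contributes $F(P^t)$. By \eqref{eq:lower}, $F(P^t)$ is therefore locally constant modulo $L^+$. Thus $F(P)\equiv(-1)^rF(P_0)$ modulo $L^+$.

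\medskip\noindent\emph{Step 3: the general case.}
Again we may assume that $P$ is isolated. Taking $e=0$ shows that $0$ is an isolated critical point of $h$. For a general linear form $R$ in the loops and small $t\ne0$, all critical points of $h+tR$ near $0$ are non-degenerate. Apply Lemma \ref{lem:conserve} and \eqref{eq:core} to $P'=P+tR$. By \eqref{eq:lower}, $F(P)$ is congruent modulo $L^+$ to the sum of the $F(P'_V)$ over these critical points. Each summand lies in $L'$ by Step 2. This completes the induction on $r$.

\medskip
By Lemma \ref{lem:framing}(2), applied to a general $f\colon I^{\mathbf a}\to I^{\mathbf b}$, we have $F^\nu_g\in L'$. Both $F^\nu_g$ and $F(P_0)$ have constant term $1$, while elements of $L^+$ have constant term $0$. Hence $F^\nu_g-F(P_0)\in L^+$, and $L'=L(g,d)$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $Q$ be any finite quiver and let $W$ be any analytic potential.
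\begin{enumerate}
\item For every decorated module $(M,v)$ with $g$-vector $g$, there are integers $n_e$ such that
\[
CC^\nu(M,v)=X_g+\sum_en_e\,y^eX_{g+Ce}.
\]
The sum is over the nonzero $e\in\N^n$ with $g+Ce\in\mathcal G$ and $e+D(g+Ce)\le\dv M$.
\item The functions $X_g$, $g\in\mathcal G$, form a $\Z[y^{\pm1}]$-basis of $\mathcal A^\nu(Q,W)$.
\item Their coefficient-free specializations span the coefficient-free weighted algebra over $\Z$. They form a basis if $\det C\ne0$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:framing}(2) and Proposition \ref{prop:span}, we have $F^\nu_M\in L(g,\dv M)$. Comparing constant terms shows that $F^\nu_g$ has coefficient $1$. Since $x^g\hat y^e=y^ex^{g+Ce}$, this gives (1) and both spanning statements. The part of $y^eX_g$ of lowest total degree in $y$ is $y^ex^g$. These monomials are distinct, which gives independence in (2). For (3), use the grading from the proof of Theorem \ref{thm:counter}.
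\end{proof}

Part (3) applies to the quiver with potential of Section \ref{sec:counter}, so the weights repair that example.

\subsection{Comparing Bases under Mutation}

Assume now that $W$ is non-degenerate, and choose its mutations analytic using Theorem \ref{thm:HK}. Fix a vertex $k$. The premutation of $W$ is $W'=[W]+\sum[ab]b^*a^*$, summed over the paths $ab$ through $k$. A module $M$ determines maps
\[
M_{\mathrm{in}}\xrightarrow{\alpha_k}M_k\xrightarrow{\beta_k}M_{\mathrm{out}}\xrightarrow{\gamma_k}M_{\mathrm{in}},
\]
where $\gamma_k$ has components $\partial_{[ab]}[W]$. Here $\Hom(S_k,M)=\ker\beta_k$ and $\Ext^1(S_k,M)=\ker\gamma_k/\im\beta_k$. Put $y'_k=y_k^{-1}$, and $y'_j=y_jy_k^{[c_{kj}]_+}(1+y_k)^{-c_{kj}}$ for $j\ne k$. The following is a weighted version of a case of \cite[Lemma 5.2]{DWZ2}.

\begin{lemma}\label{lem:mutation}
Suppose that $\Ext^1(S_k,M)=0$ and $v_k=0$, and let $(\overline M,\overline v)=\mu_k(M,v)$. Then
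\[
F^\nu_M(y)=(1+y_k)^{-g_k}F^\nu_{\overline M}(y').
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:basic}(2), we may compute with $W'$. Under our hypothesis, the definition in \cite{DWZ1} gives $\overline M_k=\ker\alpha_k$. The arrows $a^*$ act by inclusion, and the arrows $b^*$ act by $-\gamma_k$. Put $S=\ker\beta_k$, so that $\dim S=-g_k$. Using $\beta_k$ and a projection to $S$, identify $M_k$ with $\ker\gamma_k\oplus S$.

Fix subspaces $N_j\subseteq M_j$ for $j\ne k$ which are stable under the arrows avoiding $k$ and under the composites $[ab]$. Let $\mathcal R$ be the space of matrices on the $N_j$ for the arrows avoiding $k$, together with a map $c\colon N_{\mathrm{in}}\to N_{\mathrm{out}}\oplus S$. Restricting $M$ gives a point $x\in\mathcal R$, with $c=\alpha_k|_{N_{\mathrm{in}}}$. The function $G=\Tr[W]$ is defined near $x$, with the composite arrows acting by the first component of $c$.

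Let $Y^+$ consist of the points of $\mathcal R$ together with a subspace $J\supseteq\im c$ of $N_{\mathrm{out}}\oplus S$. Let $Y^-$ consist of the points of $\mathcal R$ together with a subspace $K\subseteq\ker c$. Both are smooth, being unions of vector bundles over Grassmannians, and both are proper over $\mathcal R$. Write $m=\dim N_{\mathrm{in}}$ and $m'=\dim N_{\mathrm{out}}$. Over a point where $c$ has rank $q$,
\[
\int_Jy_k^{\dim J}=y_k^q(1+y_k)^{m'-g_k-q},\qquad\int_Ky_k^{m-\dim K}=y_k^q(1+y_k)^{m-q}.
\]
The ratio does not depend on the point. Since $\Phi_G$ commutes with proper pushforward, on the fibers over $x$ we obtain
\begin{equation}\label{eq:wall}
\int_J\nu_{G|Y^+}\;y_k^{\dim J}=(1+y_k)^{m'-m-g_k}\int_K\nu_{G|Y^-}\;y_k^{m-\dim K}.
\end{equation}

A point of $Y^+$ with a basis of $J$ is a representation $N$ of $Q$ with $N_k=J$, together with a map $N_k\to S$, subject to an open condition. So $\nu_{G|Y^+}=\nu(N)$. This vanishes unless the Jacobian relations hold, and these force $J\subseteq\ker\gamma_k\oplus S=M_k$. The left side of \eqref{eq:wall} is thus the weighted integral over the submodules of $M$ extending $(N_j)$.

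On $Y^-$, the point $(x,K)$ is not critical unless $\gamma_k(N_{\mathrm{out}})\subseteq K$, as one sees by varying $c$. If this inclusion holds, then $K$ extends $(N_j)$ to a submodule $\overline N\subseteq\overline M$, and all such submodules arise in this way. Consider representations of the premutated quiver near $\overline N$. The map $a^*$ is injective, and we again call its image $K$. Let $c_1\colon K\to N_{\mathrm{out}}$ be the restriction of the composite arrows. After choosing a local complement to $K$, we can write
\[
\Tr W'=\Tr[W]\big|_{c_1=0}+\Tr\bigl(c_1\circ(b^*+\phi)\bigr),
\]
where $\phi$ is holomorphic, does not involve $b^*$, and equals $\gamma_k$ at $\overline N$. The last term is a non-degenerate quadratic form in the coordinates $c_1$ and $b^*+\phi$, which are even in number. Hence $\nu(\overline N)=\nu_{G|Y^-}(x,K)$.

To finish, multiply \eqref{eq:wall} by $\prod_{j\ne k}y_j^{\dim N_j}$ and integrate over all $(N_j)$.
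\end{proof}

Let $\mathcal A(Q)$ and $\mathcal U(Q)$ be the cluster algebra and the upper cluster algebra of $C$, with principal coefficients and ground ring $\Z[y^{\pm1}]$.

\begin{theorem}\label{thm:cluster}
Let $Q$ be any quiver without loops and 2-cycles, and let $W$ be a non-degenerate analytic potential. Then
\[
\mathcal A(Q)\subseteq\mathcal A^\nu(Q,W)\subseteq\mathcal U(Q).
\]
Up to Laurent monomials in $y$, the basis $\{X_g\}$ of the middle term is independent of the seed and contains all cluster monomials.
\end{theorem}

\begin{proof}
In each seed, form the functions $x^gF^\nu_g(\hat y)$ from its own variables and its own quiver with potential. Consider two seeds related by mutation at $k$. By \cite{GLFS}, mutation of decorated modules induces an involutive bijection $Z_g\mapsto Z_{g'}$ of strongly reduced components, and sends general members to general members. By \cite{DWZ2}, we have $g'_k=-g_k$, so after exchanging the seeds we may assume that $g_k\le0$. We can then take $b_k=0$ in Theorem \ref{thm:param}, and Lemma \ref{lem:mutation} applies to a general member of $Z_g$.

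In this case \cite[Lemma 5.2]{DWZ2} gives $g'_j=g_j+[-c_{jk}]_+g_k$ for $j\ne k$. The exchange relation shows that $(x')^{g'}=x^g(1+\hat y_k)^{-g_k}$ up to a Laurent monomial in $y$. The variables $\hat y$ mutate by the rule $y\mapsto y'$. By Lemma \ref{lem:mutation}, the functions attached to $Z_g$ and $Z_{g'}$ therefore agree up to such a monomial.

It follows that each $X_g$ is a Laurent polynomial in every cluster. A cluster monomial is, in its own seed, the function of a component consisting of a single point $(0,v)$. Both inclusions now follow from Theorem \ref{thm:main}.
\end{proof}

We return to generalized cluster algebras, with the conventions of \cite{Nak}. We use the enlargement of exchange matrices from \cite{RW,AN}.

\begin{corollary}\label{cor:gen}
Consider a generalized cluster algebra over $\C[y^{\pm1}]$ with principal coefficients, a skew-symmetric exchange matrix, and monic reciprocal exchange polynomials in $\C[u]$ of any degrees. It lies in a subalgebra of its upper cluster algebra which has a basis of specialized generic weighted functions. Up to units, this basis contains all cluster monomials.
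\end{corollary}

\begin{proof}
Factor the $i$-th exchange polynomial as $\prod_{s=1}^{d_i}(1+t_{is}u)$. Then $\prod_st_{is}=1$, and inverting all the $t_{is}$ leaves the polynomial unchanged. Replace each vertex $i$ by $d_i$ twins $(i,s)$, and put $c_{(i,s),(j,s')}=c_{ij}$. Choose a non-degenerate analytic potential on this quiver, and specialize $y_{is}=t_{is}y_i$.

Mutation at all twins of $k$ preserves the shape of the quiver and induces the generalized matrix mutation. By induction, $\hat y_{is}=t_{is}^{\pm1}\hat y_i$ in every seed reached in this way, with a sign independent of $s$. Multiplying the exchange relations of the twins of $k$ shows that the products $\prod_sx_{is}$ are the generalized cluster variables, up to units.

Call a vector \emph{balanced} if it is constant on twins. Every $Ce$ is balanced, so by Theorem \ref{thm:main}(1) the $X_g$ with $g$ balanced span a subalgebra. The formula for $g'$ shows that the composite mutations preserve balanced vectors. By Theorem \ref{thm:cluster}, these $X_g$ are Laurent polynomials in every generalized cluster, and they include the cluster monomials up to units. They remain independent after specialization, by the argument for Theorem \ref{thm:main}(2).
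\end{proof}

\begin{remark}
Corollary \ref{cor:gen} includes the generalized cluster algebras from orbifolds in \cite{BV}. When all weights equal $1$, as for $W=0$ on any quiver, Theorem \ref{thm:main} is a statement about the usual Caldero-Chapoton map. In general the two maps differ, and we draw no conclusion about the unweighted conjecture for finite-dimensional algebras. We also do not claim that $\mathcal A^\nu(Q,W)$ always equals $\mathcal U(Q)$.
\end{remark}

\subsection{Examples}

We finish with two small instances of Theorem \ref{thm:main}.

\begin{example}
Let $Q$ have two arrows $1\to2$, and let $W=0$. An indecomposable module $M$ of dimension $(2,2)$ has $g=(2,-2)$ and $F_M=(1+y_2+y_1y_2)^2-y_1y_2$. The general module with this $g$-vector is a sum of two modules of dimension $(1,1)$. Hence
\[
CC^\nu(M,0)=X_{(2,-2)}-y_1y_2X_{(0,0)}.
\]
The correction has $e=(1,1)$ and $g+Ce=0$. In particular, the integers $n_e$ can be negative.
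\end{example}

\begin{example}
Let $Q$ be a single loop $\delta$ with $W=\delta^3$, the local piece attached to a pending arc in \cite{BV}. The Milnor fiber at the simple module $S$ has three points, so $\nu(S)=-2$. Near a nilpotent Jordan block of size two, the trace $u$ and the determinant $w$ are part of a coordinate system, and $\Tr W=u^3-3uw$. So this block has weight $1$, and
\[
CC^\nu(S,0)=X_0-2yX_0,\qquad X_{-1}=x^{-1}(1-y)^2.
\]
The unweighted function of the same block is $x^{-1}(1+y+y^2)$. Since $X_{-1}$ vanishes at $y=1$, the independence statement in Theorem \ref{thm:main}(3) cannot hold without a hypothesis.
\end{example}

\end{document}
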